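\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmax}{\lambda_{\max}}
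\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sk}{\mathsf k}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent{\it #1.}\ }

\title[Largest eigenvalue with an arbitrary variance profile]{The Largest Eigenvalue of a Deformed Gaussian Matrix with an Arbitrary Variance Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, to first order, the mean and all upper quantiles of the largest eigenvalue of $\diag(a)+H$, where $H$ is real symmetric or complex Hermitian and has independent Gaussian entries of arbitrary variances. The answer is an explicit variational formula in which every row pays the rate function of the Gaussian orthogonal or unitary ensemble. The error bound does not depend on the dimension. In particular, the norm of $H$, which Lata{\l}a, van Handel and Youssef determined up to a universal constant, is identified up to a factor $1+o(1)$ whenever the standard deviation of each entry is negligible compared with the norm. This includes critically sparse matrices, for which the prediction of free probability fails. We also obtain upper large deviations for deterministic and random deformations. The upper bound rests on a maximum principle for a Hamilton--Jacobi equation on matrices, and the lower bound on an adapted change of measure that plants an eigenvector.
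\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A random matrix added to a diagonal background is a standard model of a disordered system. Its largest eigenvalue can become large in several ways. All entries may cooperate, a few rows may be atypical, or the background itself may fluctuate. One would like to know which mechanism prevails and at what cost.

For the Gaussian orthogonal ensemble (GOE), the large deviations of the largest eigenvalue were found by Ben Arous, Dembo and Guionnet \cite{BDG}. Deterministic deformations were treated by Ma\"{\i}da \cite{Maida}, McKenna \cite{McKenna}, and Boursier and Guionnet \cite{BG}. Johansson \cite{Johansson} studied the Gaussian unitary ensemble (GUE) with a random diagonal. For that model, Wang and Yang \cite{WY} showed that a moderate deviation is divided optimally between the GUE and the diagonal, and they asked about real and non-invariant analogues. Without invariance, large deviation principles were proved by Husson \cite{Husson} and by Ducatez, Guionnet and Husson \cite{DGH} for convergent mean-field variance profiles.

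In this paper the variances are arbitrary. Let
\begin{equation}\label{eq:model}
 X=\diag(a_1,\dots,a_n)+H,
\end{equation}
where $H$ has independent centered Gaussian entries, up to symmetry, with variance profile $S=(S_{ij})$. Put
\[
 \sigma^2=\max_i\sum_jS_{ij},\qquad s_i^2=\max_jS_{ij},\qquad \sigma_*=\max_is_i,
\]
and order the rows so that $s_1\ge s_2\ge\cdots$. In this generality even the typical value of $\lmax(X)$ is a problem. Building on Bandeira and van Handel \cite{BvH}, Lata{\l}a, van Handel and Youssef \cite[Theorem~1.1]{LvHY} proved that, up to universal constants,
\begin{equation}\label{eq:LvHY}
 \E\|H\|\asymp\sigma+\max_is_i\sqrt{1+\log i}.
\end{equation}
When $\sigma_*(\log n)^{3/2}\ll\sigma$, the results of \cite{BBvH,BCSvH} identify $\lmax(X)$ with the edge of a free model, which is given by Lehner's formula \cite{Lehner}. Once $\sigma_*\sqrt{\log n}$ is comparable to $\sigma$, eigenvalues can leave the free spectrum \cite{ASTY}. For band matrices this is the threshold at which the bandwidth is of order $\log n$; see Sodin \cite[Theorem~1.3]{Sodin}. At this critical sparsity, the worst profile with given $\sigma$ and $\sigma_*$ was identified in \cite{BrvH}, and the related case of Erd\H{o}s--R\'enyi graphs was solved in \cite{ADK,TY}. To our knowledge, no formula has been available for a given variance profile.

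Our main result, Theorem~\ref{thm:main}, supplies such a formula, both for the typical value and for the whole upper tail. A deviation of probability $e^{-t}$ corresponds to a budget $t$ that is divided among the rows, each of which pays the GOE or GUE rate function. If no set of fewer than $k$ rows can block the deviation, the budget increases by $\log k$. The optimal division in \cite{WY} thus has a counterpart for every variance profile. Our theorem is macroscopic, and does not resolve the Airy scale studied there.

The usual route to large deviations, through spherical integrals, uses a mean-field structure that is absent here. For the upper bound we compare a logarithmic Laplace transform with an explicit supersolution of its Hamilton--Jacobi equation. The use of resolvents as barriers comes from Batson, Spielman and Srivastava \cite{BSS} and from the random characteristics of von Soosten and Warzel \cite{vSW}; Hamilton--Jacobi comparison is familiar from Mourrat's work on spin glasses \cite{Mourrat}. The new point is that the first-order conditions at a contact point bound all error terms without reference to the dimension. For the lower bound we build a test vector and a change of measure together, by an incremental scheme of the kind used by Montanari \cite{Montanari}. The Rayleigh quotient of that scheme before the change of measure is the quadratic case of a functional of Huang and Sellke \cite{HS}.

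Section~\ref{sec:main} states the results, and Section~\ref{sec:var} collects facts about the variational problem. Section~\ref{sec:max} proves the maximum principle, and Section~\ref{sec:local} derives local tail bounds and a localization statement from it. Section~\ref{sec:plant} constructs the change of measure. Section~\ref{sec:proof} assembles the proofs, and Section~\ref{sec:conclude} discusses what remains open. The proof of Lemma~\ref{lem:wick} is in Appendix~\ref{app:wick}.

\section{Main results}\label{sec:main}

Vectors are identified with diagonal matrices, and products, quotients and inequalities of vectors are taken componentwise. The diagonals of matrices $B,G,R$ are written $b,g,r$. When $\beta=1$ all matrices are real. The principal submatrix of $X$ indexed by $T$ is $X_T$. The letter $C$ denotes an absolute constant unless a dependence is indicated.

\subsection{Assumption and variational formula}

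\begin{assumption}\label{ass:model}
Let $\beta\in\{1,2\}$ and $a\in\R^n$, and let $S\ne0$ be symmetric with nonnegative entries. The matrix $H$ in \eqref{eq:model} is centered Gaussian, real symmetric if $\beta=1$ and complex Hermitian if $\beta=2$, with
\[
 \E H_{ij}H_{kl}=S_{ij}\bigl(\delta_{il}\delta_{jk}+(2/\beta-1)\delta_{ik}\delta_{jl}\bigr).
\]
\end{assumption}

Every real symmetric matrix with independent centered Gaussian entries has this form. The choice $S_{ij}=1/n$ gives the GOE or GUE, whose rate function is
\[
 I(y)=\frac\beta2\int_2^y\sqrt{v^2-4}\dd v,\qquad y\ge2.
\]
For $\emptyset\ne T\subset[n]$ and $t\ge0$, define
\begin{equation}\label{eq:Lambda}
 \Lambda_T(t)=\max\Bigl\{\sum_{i\in T}\Bigl(a_ir_i+y_i\sqrt{r_i(Sr)_i}\Bigr):\ \sum_{i\in T}I(y_i)\le t\Bigr\},
\end{equation}
where $r$ ranges over probability vectors supported on $T$, and $y$ over $[2,\infty)^T$. Write $\Lambda=\Lambda_{[n]}$, and set
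\begin{equation}\label{eq:Lambdastar}
 \Lambda^*(t)=\max_{1\le k\le n}\ \min_{B\subset[n],\,|B|<k}\ \Lambda_{[n]\setminus B}(t+\log k).
\end{equation}

\subsection{Main theorem}

For $t\ge1$, define the upper quantile and the scale
\[
 q(t)=\inf\{E:\Prob(\lmax(X)>E)\le e^{-t}\},\qquad
 \rho(t)=\|a\|_\infty+\sigma+\max_is_i\sqrt{t+\log i}.
\]

\begin{theorem}\label{thm:main}
For every $\delta>0$ there is a constant $C_\delta$, depending only on $\delta$, such that under Assumption~\ref{ass:model},
\begin{align}
 |q(t)-\Lambda^*(t)|&\le\delta\rho(t)+C_\delta\sigma_*\qquad\text{for all }t\ge1,\label{eq:main}\\
 |\E\lmax(X)-\Lambda^*(0)|&\le\delta\rho(1)+C_\delta\sigma_*.\label{eq:mean}
\end{align}
\end{theorem}

The first consequence is the sharp form of \eqref{eq:LvHY}.

\begin{corollary}\label{cor:norm}
Let $a=0$. Along any sequence of variance profiles with $\sigma_*=o(\E\|H\|)$,
\[
 \E\|H\|=(1+o(1))\,\Lambda^*(0).
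\]
If each profile is invariant under a transitive group of permutations and $n\to\infty$, then $\E\|H\|=(1+o(1))\,\Lambda(\log n)$.
\end{corollary}

The second statement covers periodic band matrices of every bandwidth in every lattice dimension. Next, Lemma~\ref{lem:forms} gives $\Lambda(t)\le\Lambda^*(t)\le\Lambda(t)+2\sigma_*\sqrt{\log n}$. So when $\sigma_*\sqrt{\log n}$ is small, $\Lambda$ is the inverse of the large deviation cost:

\begin{corollary}\label{cor:LD}
If $\|a\|_\infty$, $\sigma$ and $\sigma_*^2t$ stay bounded, $t\ge1$, and $\sigma_*^2(1+\log n)\to0$, then $q(t)-\Lambda(t)\to0$.
\end{corollary}

Neither $a$ nor $S$ is required to converge. This uniformity lets us randomize the diagonal, which gives a macroscopic analogue of the right-tail infimal convolution in \cite{WY}. Below, $\KL$ denotes relative entropy.

\begin{corollary}\label{cor:random}
Let $S_{ij}=1/n$, and let the $a_i$ be i.i.d., independent of $H$, with a compactly supported law $\mu$. For $\tau>0$, the upper $e^{-\tau n}$-quantile of $\lmax(X)$ under the joint law converges to
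\[
 \Lambda_\mu(\tau)=\sup\Bigl\{\int\bigl(xf(x)+y(x)\sqrt{f(x)}\bigr)\dd\nu(x):\ \KL(\nu|\mu)+\int I(y)\dd\nu\le\tau\Bigr\}.
\]
Here $\nu$ is a probability measure, $f$ is a probability density with respect to $\nu$, and $y\ge2$.
\end{corollary}

\begin{remark}\label{rem:average}
Suppose a class of indices has identical $a_i$ and identical rows of $S$. Replacing $r_i$ and $y_i^2$ by their class averages does not decrease the objective in \eqref{eq:Lambda}, by Cauchy--Schwarz. It does not increase the cost, since $v\mapsto I(\sqrt v)$ is convex. Hence, if every entry $S^0_{ij}$ of a profile is replaced by a $W\times W$ block with entries $S^0_{ij}/W$, then $\Lambda(t)=\Lambda^0(t/W)$, where $\Lambda^0$ belongs to $S^0$. For the GOE and GUE this gives $\Lambda(\tau n)=I^{-1}(\tau)$. For a homogeneous block band matrix the norm is asymptotic to $\Lambda^0(W^{-1}\log n)$.
\end{remark}

\begin{remark}
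The value $\Lambda(0)$ is Lehner's edge; see \eqref{eq:dual}. An error of order $\sigma_*$ cannot be avoided in Theorem~\ref{thm:main}, as $n=1$ shows.
\end{remark}

\section{The variational problem and the Dyson equation}\label{sec:var}

\subsection{Gaussian preliminaries}

For self-adjoint $B$ and $G$,
\begin{equation}\label{eq:cov}
\begin{gathered}
 \Var\Tr BH=\frac2\beta\sum_{i,j}S_{ij}|B_{ij}|^2,\\
 \E\Tr GHBH=\ip g{Sb}+\Bigl(\frac2\beta-1\Bigr)\sum_{i,j}S_{ij}G_{ij}B_{ij}.
\end{gathered}
\end{equation}
Thus $\lmax(X)$ is a $\sqrt2\sigma_*$-Lipschitz function of a standard Gaussian vector. Gaussian isoperimetry gives
\begin{equation}\label{eq:iso}
 q(t+s)\le q(t)+2\sigma_*\sqrt s,\qquad |q(1)-\E\lmax(X)|\le C\sigma_*.
\end{equation}

Let $H_1,\dots,H_J$ be independent with profile $S/J$. A \emph{monomial} is a product $M=D_0H_{j_1}D_1\cdots H_{j_p}D_p$ with deterministic diagonal $D_l$. Its \emph{noncrossing part} $\mathcal N(M)$ is the sum over noncrossing pairings of factors with equal indices. Each pairing is evaluated by repeating the contraction $H_jDH_j\mapsto SD/J$, where $SD$ means $S$ applied to the vector $D$.

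\begin{lemma}\label{lem:wick}
Let $\sigma\le1$ and $\sigma_*\le\eps\le1$, and let $v$ be deterministic. With $\omega=|v|^2\prod_l\|D_l\|$,
\[
 |\E\ip v{Mv}-\ip v{\mathcal N(M)v}|\le C_p\eps^2\omega,\qquad \Var\ip v{Mv}\le C_p\eps^2\omega^2.
\]
\end{lemma}

\subsection{Equivalent forms}

Let $\sk(z)=\int_0^z\sqrt{4+v^2}\dd v$. If $z=2\sinh(u/2)$ and $y=\sk'(z)=2\cosh(u/2)$, then
\begin{equation}\label{eq:param}
 \sk(z)=\sinh u+u,\qquad \frac2\beta I(y)=\sinh u-u,\qquad yz=2\sinh u.
\end{equation}
Thus $\sk$ is the Legendre transform of $2I/\beta$. For scalars $b,d\ge0$ we also have
\begin{equation}\label{eq:scalar}
 \inf_{w,g>0}\bigl(wg-1-\log(wg)+bw+dg\bigr)=\sk(\sqrt{bd})-\frac{bd}2.
\end{equation}
Indeed, minimizing over $w$ leaves $\log(1+b/g)+dg$. For $z=\sqrt{bd}>0$ the minimum is at $dg=1-e^{-u}$ and equals $u+1-e^{-u}$.

\begin{lemma}\label{lem:forms}
If $\sum_iI(y_i)\le t$ and $r,r'\ge0$, then
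\begin{equation}\label{eq:CS}
 \sum_iy_i\sqrt{r_i(Sr')_i}\le(2\sigma+2\sigma_*\sqrt t)\sqrt{\|r\|_1\|r'\|_1}.
\end{equation}
Moreover $\Lambda(t+s)\le\Lambda(t)+2\sigma_*\sqrt s$, and
\begin{align}
 \Lambda(t)&=\max_{\sum I(y_i)\le t}\ \inf_{g>0}\ \max_i\Bigl(a_i+\frac{y_i^2}{4g_i}+(Sg)_i\Bigr),\label{eq:dual}\\
 \max_{\sum I(y_i)\le t}\sum_iy_iz_i&=\inf_{\theta>0}\frac1\theta\Bigl(\frac{2t}\beta+\sum_i\sk(\theta z_i)\Bigr),\qquad z\in[0,\infty)^n.\label{eq:theta}
\end{align}
\end{lemma}

\begin{proof}
Since $I(y)\ge(y-2)^2/4$, Cauchy--Schwarz bounds the contribution of $y_i-2$ to \eqref{eq:CS} by the term with $\sigma_*$. It bounds the contribution of $2$ by the term with $\sigma$. If $y$ is admissible for $t+s$, then $2+\frac t{t+s}(y-2)$ is admissible for $t$ by convexity, and the objective drops by at most $\frac s{t+s}\,2\sigma_*\sqrt{t+s}\le2\sigma_*\sqrt s$. Formula \eqref{eq:dual} follows from $y\sqrt{rd}=\inf_g(y^2r/(4g)+gd)$, the symmetry of $S$, and the minimax theorem. Formula \eqref{eq:theta} is Lagrange duality.
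\end{proof}

\subsection{The Dyson equation}

\begin{lemma}\label{lem:dyson}
Let $\sigma\le1$ and $E>\Lambda(0)$. The equation $a+1/m+Sm=E$ has a positive solution $m=m(E)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $g>0$ and $a+1/g+Sg\le E$, then $m\le g$. Also $m\le(E-\Lambda(0))^{-1}$.
\item One has $m_i=\int(E-x)^{-1}\dd\mu_i(x)$, where $\mu_i$ is a probability measure on $[-\|a\|_\infty-2,\Lambda(0)]$ with moments $\mathcal N(X^p)_{ii}$.
\item Let $m^B$ be the solution for the submatrix on $[n]\setminus B$, extended by zero. Then $m^B\le m$. If $E\ge\Lambda(0)+2\delta$, then $\|m-m^B\|_1\le\delta^{-2}\|E-a\|_\infty|B|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:dual}, a vector $g$ as in (i) exists at every level $E'>\Lambda(0)$. The iterates $m^{(0)}=0$, $m^{(k+1)}=(E-a-Sm^{(k)})^{-1}$ increase and stay below every such $g$ with $E'\le E$. Their limit $m$ satisfies $1/m\ge E-a-Sg\ge E-E'$. This proves (i).

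Consider the tree of finite sequences $(i,i_1,\dots,i_k)$, with potential $a_{i_k}$ and with hopping $\sqrt{S_{i_ki_{k+1}}}$ to each child. This operator has norm at most $\|a\|_\infty+2$, and its moments at the root are $\mathcal N(X^p)_{ii}$. Truncate the tree and eliminate vertices from the leaves upward in $E$ minus the operator. The pivots are the positive numbers $1/m^{(k)}_j$. Letting the depth grow gives (ii).

For (iii), part (i) gives $\Delta=m-m^B\ge0$. Off $B$ one has $\Delta=mm^BS\Delta\le m^2S\Delta$, so $(m^{-2}-S)\Delta\le(E-a)\one_B$. The vector $v=m(E-\delta)-m(E)$ satisfies $0\le v\le1/\delta$ and $(m^{-2}-S)v\ge\delta$. Therefore $\delta\|\Delta\|_1\le\ip v{(m^{-2}-S)\Delta}\le\delta^{-1}\|E-a\|_\infty|B|$.
\end{proof}

\section{A maximum principle for constrained eigenvalues}\label{sec:max}

In Sections~\ref{sec:max}--\ref{sec:plant} we assume
\[
 \sigma\le1,\qquad \sigma_*\le\eps\le1.
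\]
A \emph{density matrix} is a positive semidefinite matrix of trace one. For positive definite $W$ and $G$, put
\[
 \Delta(W,G)=\Tr WG-\log\det(WG)-n\ge0.
\]

\subsection{The comparison inequality}

\begin{proposition}\label{prop:max}
Let $\cR$ be a compact convex set of density matrices, and let $\varphi(A)=\max_{R\in\cR}\Tr AR$. Let $\pi$ be a positive probability vector, and define $c$ and $\varpi>0$ by
\[
 c=\max_{\cR}\ip r{Sr},\qquad \varpi^2=\eps^2+\max_{\cR}\sum_is_i^2r_i\log_+\frac{r_i}{\pi_i}.
\]
Let $\Theta\ge1$ and $0<\theta\le\Theta\eps^{-2}$. For all real diagonal $Z$ and positive definite $W,G$,
\begin{equation}\label{eq:max}
 \frac2{\beta\theta}\log\E e^{\beta\theta\varphi(Z-W+H)/2}
 \le\max_{\cR}\ip{Z+Sg}r+\frac{\Delta(W,G)}\theta+\frac{\theta c}2+C\varpi+C\Theta^4\eps^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume that all $S_{ij}$ are positive and that $R\succeq\mu I$ on $\cR$ for some $\mu>0$. Write $H=\sum_\alpha\gamma_\alpha A_\alpha$ with independent standard Gaussians $\gamma_\alpha$, and put
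\[
 u(\tau,A)=\frac2\beta\log\E\exp\Bigl(\frac{\beta\theta}2\varphi(A+\sqrt\tau H)\Bigr).
\]
For $\tau>0$ this function is smooth. Its gradient $B=\nabla_Au$ is an average of gradients of $\theta\varphi$, so $B\in\theta\cR$. The heat equation and \eqref{eq:cov} give
\begin{equation}\label{eq:HJ}
 2\partial_\tau u=\sum_\alpha\nabla^2u[A_\alpha,A_\alpha]+\sum_{i,j}S_{ij}|B_{ij}|^2.
\end{equation}

\step{The barrier}
Let $V$ be the vector $Z+Sg$ in \eqref{eq:max}. We keep $V$ fixed and from now on treat $Z,W,G$ as variables. Set
\[
 \nu_i=s_i^2/\varpi,\qquad \Omega(Z)=\sum_i\pi_i\nu_ie^{(Z_i-V_i)/\nu_i}.
\]
Then $\Omega(V)\le\varpi$. The inequality $xr_i\le\pi_ie^x+r_i\log_+(r_i/\pi_i)$ gives
\begin{equation}\label{eq:gibbs}
 \ip Zr\le\Omega(Z)+\ip Vr+\varpi,\qquad R\in\cR.
\end{equation}
For $\tau\in[0,1]$ and an additional self-adjoint variable $Y$, define
\begin{align*}
 \Xi&=u(\tau,Z+Y-W)-\Delta(W,G)-\theta\,\Omega(Z+\tau Sg)-\frac{\theta\|Y\|_\HS^2}{2\sqrt\eps}-\theta e(\tau),\\
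 e(\tau)&=\tau\theta c/2+C_1\bigl(\varpi\tau+\Theta^4\eps^{1/4}\sqrt\tau\bigr).
\end{align*}
We claim that, for a large absolute constant $C_1$,
\begin{equation}\label{eq:claim}
 \Xi\le\theta\bigl(\max_\cR\ip Vr+\varpi+\sqrt\eps\bigr).
\end{equation}
Taking $\tau=1$ and $Y=0$ then proves \eqref{eq:max}.

We have $u(\tau,\cdot)=\theta\varphi+O(\sqrt\tau)$ uniformly, with a constant depending on the fixed data. By \eqref{eq:gibbs} and $\Tr YR\le\|Y\|_\HS$, the claim holds up to $O(\sqrt\tau)$. Suppose it fails. Then $\tau$ is bounded away from zero along a maximizing sequence for $\Xi$. With $Z'=Z+\tau Sg$,
\[
 \Tr R(Z-W)\le\ip{Z'}r-\tau(\min S_{ij})\Tr G-\mu\Tr W.
\]
Also $\ip{Z'}r-\Omega(Z')\to-\infty$ as $|Z'|\to\infty$, uniformly for $r\in[\mu,1]^n$. Hence $Z,Y,W,G$ and $\Delta(W,G)$ stay bounded along the sequence, and so do $W^{-1}$ and $G^{-1}$. The maximum is therefore attained, at a point with $\tau\in(0,1]$. We work at this point.

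\step{First-order conditions}
Let $B=\nabla_Au$ and let $D$ be the diagonal matrix $\tau Sb$. Stationarity in $Z,W,G$, and $\partial_\tau\Xi\ge0$, give
\begin{equation}\label{eq:foc}
 b=\theta\nabla\Omega,\quad W^{-1}=G+B,\quad G^{-1}=W+D,\quad \partial_\tau u\ge\ip g{Sb}+\theta e'(\tau).
\end{equation}
Choose a basis $(v_p)$ with $\ip{v_p}{Dv_q}=\delta_{pq}$ and $G=\sum_px_pv_pv_p^*$. By \eqref{eq:foc}, $0<x_p<1$ and
\[
 B=\sum_pz_pv_pv_p^*,\qquad z_p=\frac{x_p^2}{1-x_p}.
\]
Call $p$ \emph{large} if $z_p>\eps^{-3/2}$. Let $G'$ and $B'$ be the parts of $G$ and $B$ with large $p$, and put $B''=B-B'$. Then
\begin{equation}\label{eq:dom}
 GDG\preceq B,\qquad G'DG'\preceq B,\qquad B''DB''\preceq\eps^{-3/2}B.
\end{equation}

\step{Two dimension-free estimates}
Let $N$ be self-adjoint with $NDN\preceq\lambda B$. By Cauchy--Schwarz,
\begin{equation}\label{eq:est1}
 \sum_{i,j}S_{ij}\sqrt{b_ib_j}\,|N_{ij}|
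 \le(\Tr NDN)^{1/2}\Bigl(\sum_{i,j}\frac{S_{ij}^2b_ib_j}{\tau(Sb)_j}\Bigr)^{1/2}
 \le\eps\theta\sqrt{\lambda/\tau}.
\end{equation}
If $\lambda=1$, we also have
\begin{equation}\label{eq:est2}
 \sum_\alpha\sum_i\frac{b_i}{\nu_i}\Bigl(\tau\sum_jS_{ij}(NA_\alpha N)_{jj}\Bigr)^2\le2\varpi\theta.
\end{equation}
To see this, let $\cK=(|N_{ij}|^2)$, which is positive semidefinite when $N$ is; we use \eqref{eq:est2} only for $N=G$ and $N=G'$. Since $\tau\cK Sb\le b$ and $b>0$, the entrywise nonnegative matrix $\tau\cK S$ has spectral radius at most one. Hence $\tau\cK^{1/2}S\cK^{1/2}\preceq I$ and $\tau\cK S\cK\preceq\cK$. The positive semidefinite matrix $N\diag(Se_i)N$ has diagonal $\cK Se_i$. By \eqref{eq:cov}, the sum over $\alpha$ of the square in \eqref{eq:est2} is therefore at most
\[
 2\tau^2(S\cK S\cK S)_{ii}\le2\tau(S\cK S)_{ii}\le2s_i^2\,\tau\sum_{j,l}\cK_{lj}S_{ji}.
\]
Multiplying by $b_i/\nu_i$ and summing gives $2\varpi\sum_l(\tau\cK Sb)_l\le2\varpi\theta$.

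\step{Second-order conditions}
Put
\[
 \Pi=\sum_{p\text{ large}}v_pv_p^*D,\qquad Y_\alpha=\Pi^*A_\alpha\Pi,\qquad M_\alpha=A_\alpha-Y_\alpha.
\]
Move $(Y,W,G)$ along the line with direction $(Y_\alpha,-M_\alpha,GM_\alpha G)$. The argument of $u$ moves in direction $A_\alpha$. Since the second derivative of $\Xi$ is nonpositive,
\begin{equation}\label{eq:soc}
 \nabla^2u[A_\alpha,A_\alpha]\le\cQ(M_\alpha)+\sum_i\frac{b_i}{\nu_i}\Bigl(\tau\sum_jS_{ij}(GM_\alpha G)_{jj}\Bigr)^2+\frac{\theta\|Y_\alpha\|_\HS^2}{\sqrt\eps}.
\end{equation}
Here the second derivative of $\Delta$ is
\begin{align*}
 \cQ(M)&=\Tr(W^{-1}M)^2-\Tr(GM)^2\\
 &=\sum_{p,q}\bigl((x_p+z_p)(x_q+z_q)-x_px_q\bigr)|\ip{v_p}{Mv_q}|^2.
\end{align*}

We sum \eqref{eq:soc} over $\alpha$. Since $GM_\alpha G=GA_\alpha G-G'A_\alpha G'$, the middle terms add up to at most $8\varpi\theta$, by \eqref{eq:dom} and \eqref{eq:est2}. Next, $\|D\|\le\eps^2\theta\le\Theta$ and $\sum_{p\text{ large}}|v_p|^2\le\eps^{3/2}\theta$. Hence
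\[
 \sum_\alpha\|Y_\alpha\|_\HS^2\le\|D\|^2\sum_{p,q\text{ large}}\E|\ip{v_p}{Hv_q}|^2\le2\Theta^2\eps^5\theta^2\le2\Theta^4\eps.
\]
Finally, $\ip{v_p}{M_\alpha v_q}$ vanishes when both indices are large and equals $\ip{v_p}{A_\alpha v_q}$ otherwise. Thus $\cQ(M_\alpha)\le\cQ(A_\alpha)-\Tr(B'A_\alpha)^2$. By \eqref{eq:dom} and \eqref{eq:est1},
\[
 \sum_{i,j}S_{ij}\Bigl(\bigl||B_{ij}|^2-|B'_{ij}|^2\bigr|+|G_{ij}B_{ij}|\Bigr)\le\frac{3\eps^{1/4}\theta}{\sqrt\tau}.
\]
Together with \eqref{eq:cov} and $|B'_{ij}|^2\le b'_ib'_j$, this yields
\begin{align*}
 \sum_\alpha\cQ(M_\alpha)&\le2\ip g{Sb}+\ip b{Sb}-\ip{b'}{Sb'}+C\eps^{1/4}\theta/\sqrt\tau,\\
 \sum_{i,j}S_{ij}|B_{ij}|^2&\le\ip{b'}{Sb'}+C\eps^{1/4}\theta/\sqrt\tau.
\end{align*}
The terms $\ip{b'}{Sb'}$ cancel in \eqref{eq:HJ}, and $\ip b{Sb}\le\theta^2c$. We obtain
\[
 \partial_\tau u\le\ip g{Sb}+\theta\Bigl(\frac{\theta c}2+C\varpi+\frac{C\Theta^4\eps^{1/4}}{\sqrt\tau}\Bigr).
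\]
For $C_1$ large this contradicts \eqref{eq:foc}, which proves \eqref{eq:claim}.
\end{proof}

\subsection{Two consequences}

The first allows a non-diagonal deformation.

\begin{corollary}\label{cor:free}
Let $A$ be deterministic and self-adjoint, and let $Z$ be diagonal with $Z-A\succ0$. With $G=(Z-A)^{-1}$,
\[
 \E\lmax(A+H)\le\max_i(Z+Sg)_i+C\max_is_i\sqrt{1+\log i}+C\eps^{1/4}.
\]
\end{corollary}

\begin{proof}
Let $\cR$ consist of all density matrices, and take $\pi_i\propto i^{-2}$ and $W=G^{-1}$. Apply Jensen's inequality in \eqref{eq:max} and let $\theta\downarrow0$.
\end{proof}

For a compact convex set $K$ of probability vectors, let $\varphi_K(A)$ be the maximum of $\Tr AR$ over density matrices with $r\in K$.

\begin{corollary}\label{cor:K}
Suppose $r_i\le n^{-1}\exp(\eps^{-7/4})$ for all $r\in K$ and all $i$. Then
\[
 \E\varphi_K(X)\le\Lambda(0)+C\eps^{1/8}.
\]
If in addition $\ip r{Sr}$ varies by at most $\gamma\eps^2$ on $K$, then for $t\le M\eps^{-2}$ and $\Theta\ge1$,
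\[
 \Prob\bigl(\varphi_K(X)>\Lambda(t)+2M/\Theta+\Theta\gamma+C\Theta^4\eps^{1/8}\bigr)\le e^{-t}.
\]
\end{corollary}

\begin{proof}
Take $\pi$ uniform, so that $\varpi\le2\eps^{1/8}$. Take $W=w$ and $G=g$ diagonal and $Z=a+w$. The first claim follows from $w=1/g$, $\theta\downarrow0$ and \eqref{eq:dual}.

The function $\ip{a+w+Sg}r+\Delta(w,g)/\theta$ is linear in $r$ and convex in $(\log w,\log g)$. Put $\kappa=1/\theta$ and $z_i=\sqrt{r_i(Sr)_i}$. By the minimax theorem, \eqref{eq:scalar} and Markov's inequality, $\varphi_K(X)$ exceeds $\max_Kf(\kappa,\cdot)+C\Theta^4\eps^{1/8}$ with probability at most $e^{-t}$, where
\[
 f(\kappa,r)=\ip ar+\frac{2t\kappa}\beta+\kappa\sum_i\sk(z_i/\kappa)+\frac{c-\ip r{Sr}}{2\kappa}.
\]
This function is concave in $r$, being an infimum of affine functions. It is convex in $\kappa$, because $\sk$ is convex and $c\ge\ip r{Sr}$. So the infimum over $\kappa\ge\eps^2/\Theta$ commutes with the maximum over $K$. In this range the last term is at most $\Theta\gamma/2$. The third term is nonincreasing in $\kappa$, so restricting to this range raises the infimum in \eqref{eq:theta} by at most $2t\eps^2/(\beta\Theta)\le2M/\Theta$.
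\end{proof}

\section{Local tails and localization}\label{sec:local}

In this section $\delta\in(0,1)$ and $M\ge1$ are fixed, and $\eps$ is sufficiently small in terms of them.

\subsection{Matrices of subcritical size}

\begin{proposition}\label{prop:small}
If $\log n\le\eps^{-7/4}$ and $0\le t\le M\eps^{-2}$, then
\[
 \Prob\bigl(\lmax(X)>\Lambda(t)+\delta\bigr)\le\exp\bigl(-t-\delta^2\eps^{-2}/20\bigr).
\]
\end{proposition}

\begin{proof}
We cover the simplex by Maurey's empirical method \cite{Pisier}. For $p=2\log(1/\eps)$, every column of $S$ has $\ell^p$ norm at most $e\eps^2$. Let $\hat r$ be the empirical law of $k$ independent samples from a probability vector $r$. Symmetrization and Khintchine's inequality give $\E\|S(r-\hat r)\|_p\le C\eps^2\sqrt{p/k}$. For fixed $\gamma>0$, take $k=\lceil Cp/\gamma^2\rceil$. The simplex is then covered by at most $n^k=\exp(o(\eps^{-2}))$ convex sets
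\[
 K=\{r:\|S(r-\hat r)\|_\infty\le\gamma\eps^2/4\}.
\]
On each of them $|\ip r{Sr}-\ip{\hat r}{S\hat r}|\le\gamma\eps^2/2$, and $\lmax(X)=\max_K\varphi_K(X)$.

Apply Corollary~\ref{cor:K} at $t'=t+\delta^2\eps^{-2}/16$. Choose first $\Theta$ large and then $\gamma$ small, so that its error is below $\delta/2$. Since $\Lambda(t')\le\Lambda(t)+\delta/2$, a union bound finishes the proof.
\end{proof}

\subsection{Outliers are localized}

Give $[n]$ the graph distance in which $i$ and $j$ are adjacent when $S_{ij}>0$. We use the following observation twice. Suppose the indices are sorted into integer levels, and adjacent indices differ by at most one level. Keep only the entries of $H$ between levels $l$ and $l+1$, for $l$ in any given set. The resulting matrix $H^\circ$ satisfies
\begin{equation}\label{eq:levels}
 \|H^\circ\|\le2\|H\|,
\end{equation}
because its upper part is a direct sum of submatrices of $H$.

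\begin{proposition}\label{prop:local}
Suppose all degrees are at most $\eps^{-3}$ and $\log n\le M\eps^{-2}$. Let $T_i$ be the ball of radius $\eps^{-3/2}$ about $i$, so that $\log|T_i|\le\eps^{-7/4}$. Outside an event of probability $\exp(-2M\eps^{-2})$, the bound $\|H\|\le M$ implies
\[
 \lmax(X)\le\max\bigl\{\Lambda(0),\ \max_i\lmax(X_{T_i})\bigr\}+\delta.
\]
\end{proposition}

\begin{proof}
\noindent{\it Decomposing the top eigenvector.}\
We iterate the IMS localization formula. Assume $\|H\|\le M$. Let $L=\lceil\eps^{-4/3}\rceil$ and $P=\lceil2M\eps^{-2}\rceil+1$. The \emph{local mass} of a vector $v$ at $i$ is $\sum_{\dist(i,j)\le1}|v_j|^2$.

Let $\psi_0$ be a unit top eigenvector. Given $\psi_p$ with all local masses at most $2^{-p}$, let $F_p$ be the set where its local mass exceeds $2^{-p-1}$. Put
\[
 \alpha_i=\frac\pi{2L}\min\bigl\{(\dist(i,F_p)-1)_+,L\bigr\},\qquad v_p=(\cos\alpha)\psi_p,\qquad\psi_{p+1}=(\sin\alpha)\psi_p.
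\]
Then $\psi_{p+1}$ has local masses at most $2^{-p-1}$. The matrix $X-(\cos\alpha)X(\cos\alpha)-(\sin\alpha)X(\sin\alpha)$ has entries $H_{ij}(1-\cos(\alpha_i-\alpha_j))$. By \eqref{eq:levels} its norm is at most $3M/L^2$. Hence
\[
 \lmax(X)\le\sum_{p<P}\ip{v_p}{Xv_p}+\lmax(X)|\psi_P|^2+3MP/L^2.
\]
Here $\sum_{p<P}|v_p|^2=1-|\psi_P|^2\ge1-n2^{-P}\ge1/2$. So some $v_p$ has Rayleigh quotient at least $\lmax(X)-\delta/2$.

Choose a maximal subset of $F_p$ with mutual distances at least $3$, and call its points centers. Link two centers if their distance is at most $2L+5$. The $(L+2)$-neighborhoods of the linked components cover the support of $v_p$, and they are disjoint and nonadjacent. So for some component $F$, the restriction $v$ of $v_p$ to its neighborhood $T$ has Rayleigh quotient at least $\lmax(X)-\delta/2$. Since $|v|^2\ge2^{-p-1}|F|$, the profile $r_i=|v_i|^2/|v|^2$ belongs to
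\[
 K_F=\{r\text{ supported on }T:\ \textstyle\sum_{\dist(i,j)\le1}r_j\le2/|F|\text{ for all }i\}.
\]
If $|F|\le N_0:=1000M/\delta^2$, then $T$ lies in some $T_i$, and we are done.

\step{Excluding large components}
Fix a linked set $F$ of size $N>N_0$, with $K_F\ne\emptyset$. Since $|T|\le N\eps^{-3(L+3)}$, Corollary~\ref{cor:K} applies to $X_T$ and gives $\E\varphi_{K_F}(X)\le\Lambda(0)+\delta/4$. On $K_F$ one has $\Var\Tr RH\le2\ip r{Sr}\le4\eps^2/N$. Gaussian concentration gives
\[
 \Prob\bigl(\varphi_{K_F}(X)>\Lambda(0)+\delta/2\bigr)\le\exp\bigl(-\delta^2N\eps^{-2}/128\bigr).
\]
The linking graph has degrees at most $d=\eps^{-3(2L+6)}$, so there are at most $n(ed)^N\le n\exp(N\eps^{-7/4})$ such sets. The union bound over $N>N_0$ is below $\exp(-2M\eps^{-2})$.
\end{proof}

\section{Planting an eigenvector}\label{sec:plant}

Write $H=H_1+\dots+H_J$ with independent summands of profile $S/J$. A \emph{tilt supported on} $U\subset[n]$ is a density
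\[
 \mathcal L=\prod_{j=1}^J\exp\Bigl(\Tr M_jH_j-\frac1{\beta J}\sum_{i,l}S_{il}|(M_j)_{il}|^2\Bigr),
\]
where $M_j$ is self-adjoint, vanishes outside $U\times U$, and is a function of $H_1,\dots,H_{j-1}$. Successive conditioning shows that
\begin{equation}\label{eq:orth}
 \E\mathcal L=1,\qquad \E\mathcal L\mathcal L'=1\quad\text{if $\mathcal L$ and $\mathcal L'$ have disjoint supports.}
\end{equation}

\begin{proposition}\label{prop:plant}
For $\delta\in(0,1)$ there are $J$ and $C_\delta$ such that the following holds for all sufficiently small $\eps$. If $\|a\|_\infty\le1$ and $0<t\le2\eps^{-2}$, there is a tilt, supported on a deterministic set of size at most $C_\delta\eps^{-2}$, with
\[
 \E\bigl[\mathcal L;\ \log\mathcal L\le t+\delta^2\eps^{-2}/2,\ \lmax(X)\ge\Lambda(t)-\delta\bigr]\ge1/2.
\]
\end{proposition}

\begin{proof}
Put $\Theta=8/\delta$, and let $r$ be optimal for $\Lambda(t)$. We restrict to the support of $r$. Let $\theta$ be the largest number in $(0,\Theta\eps^{-2}]$ for which $y_i=(4+\theta^2r_i(Sr)_i)^{1/2}$ satisfies $\sum_iI(y_i)\le t$. If this constraint is tight, then $y$ is optimal for $r$. Otherwise $\theta=\Theta\eps^{-2}$, and $z\sk'(z)\ge\sk(z)$ and \eqref{eq:theta} show that $y$ loses at most $2t/(\beta\theta)$. In both cases
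\begin{equation}\label{eq:target}
 \ell:=\ip ar+\sum_iy_i\sqrt{r_i(Sr)_i}\ge\Lambda(t)-\delta/2.
\end{equation}
Set $b=\theta r$, $d=Sb$, and $y_i=2\cosh(u_i/2)$. Then $b_id_i=2\cosh u_i-2$ and $\sum_iu_i\le\sum_i\sqrt{b_id_i}\le\theta$. We will fix a small $\eta>0$ depending on $\delta$, and take $J=\lceil1/\eta\rceil$.

\step{A path of profiles}
For $d_i>0$ let $\kappa_i=d_i/(e^{u_i}-1)$. Direct integration gives
\[
 \int_0^{d_i}\!\frac{\dd w}{\kappa_i+w}=u_i,\qquad
 \int_0^{d_i}\!\frac{\dd w}{(\kappa_i+w)^2}=b_i,\qquad
 \int_0^{d_i}\!\frac{w\dd w}{(\kappa_i+w)^2}=u_i-1+e^{-u_i}.
\]
Define
\[
 \gamma_i(w)=\frac{1-\eta}{\kappa_i+\eta+w},\qquad\Psi_i(w)=b_i-\int_w^{d_i}\gamma_i^2.
\]
If $d_i=0$, put $\gamma_i=0$ and $\Psi_i=b_i$. The functions $\Psi_i$ are nondecreasing and concave, with $\Psi_i(0)\ge\eta b_i$. Comparing with the three integrals above,
\begin{equation}\label{eq:ints}
\begin{gathered}
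 \sum_i\int_0^{d_i}\gamma_i\dd w\ge\sum_iu_i-2\eta\theta,\\
 \sum_i\int_0^{d_i}w\gamma_i^2\dd w=\sum_i(u_i-1+e^{-u_i})+O(\eta\theta).
\end{gathered}
\end{equation}

Consider the equations $b(s)=\Psi(w(s))$ and $w(s)=sSb(s)$, which $b(1)=b$ solves. At any solution with $0\le w\le d$, concavity gives $\Psi'(w)w\le\Psi(w)-\Psi(0)\le(1-\eta)b(s)$. So the nonnegative matrix $s\Psi'(w)S$ has spectral radius at most $1-\eta$. By the implicit function theorem, the solution extends to a smooth nondecreasing path on $[0,1]$.

Put $Q(s)=\ip{b(s)}{Sb(s)}\le\Theta\theta$. Since $\mathrm d(sQ)=Q\dd s+2\ip{w}{\mathrm db}$, equation \eqref{eq:ints} gives
\begin{equation}\label{eq:Q}
 \int_0^1Q\dd s=\ip bd-2\sum_i\int_0^{d_i}w\gamma_i^2\dd w=2\sum_i(\sinh u_i-u_i)+O(\eta\theta).
\end{equation}

\step{The test vectors}
Let $b^j=b(j/J)$, $w^j=w(j/J)$ and $c^0=b^0$. For $1\le j\le J$ put
\[
 c^j=b^j-b^{j-1},\qquad g^j=\Bigl(\frac{c^j}{w^j-w^{j-1}}\Bigr)^{1/2}\le\frac1\eta,
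\]
with the convention $0/0=0$. For a nonempty word $\omega$ in the letters $1,\dots,J$, let $g^\omega=g^{\max\omega}$, and let $\omega^-$ be $\omega$ without its last letter. Put $\max\emptyset=0$, $v_\emptyset=\sqrt{b^0}$ and $p_\emptyset=b^0$. Define recursively
\begin{align*}
 v_{\omega j}&=g^{\omega j}\bigl(H_jv_\omega-\one\{\omega\text{ ends in }j\}J^{-1}(Sg^\omega)v_{\omega^-}\bigr),\\
 p_{\omega j}&=J^{-1}(g^{\omega j})^2Sp_\omega.
\end{align*}
Thus $v_\omega$ is a monomial applied to $v_\emptyset$, summed with alternating signs over all contractions of disjoint pairs of neighboring factors. By inclusion--exclusion, a noncrossing pairing of two such expressions survives only if it has no pair inside either word. It must then match the two words letter by letter.

Write $\approx$ for equality up to an error of $L^1$ norm $O(\eps\theta)$, with a constant depending only on $\delta$. For words of bounded length and bounded diagonal $D$, Lemma~\ref{lem:wick} gives
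\begin{equation}\label{eq:words}
 \ip{v_{\omega'}}{Dv_\omega}\approx\one\{\omega=\omega'\}\ip D{p_\omega},\qquad
 \ip{v_{\omega j}}{H_jv_\omega}\approx\|p_{\omega j}/g^{\omega j}\|_1.
\end{equation}
The first error is in fact $O(\eps\theta\|D\|)$ in $L^2$. Solving the recursion for $H_jv_\omega$ shows in the same way that $\ip{v_{\omega'}}{H_jv_\omega}\approx0$ unless $\omega'=\omega j$ or $\omega=\omega'j$.

To sum the $p_\omega$, let $\mathcal T$ act on sequences $x=(x^0,\dots,x^J)$ of vectors by
\[
 (\mathcal Tx)^0=0,\qquad(\mathcal Tx)^j=J^{-1}(g^j)^2S(x^0+\dots+x^{j-1}+jx^j).
\]
With $e=(b^0,0,\dots,0)$, the sum of $p_\omega$ over words of length $k$ and maximum $j$ is $(\mathcal T^ke)^j$. The definition of $g^j$ gives $c=e+\mathcal Tc$, and $b^0\ge\eta b$ gives $\mathcal Te\ge(\eta/J)\mathcal Tc$. Hence $\mathcal T^{K+1}c\le(1-\eta/J)^Kc\le\eta c$ for some $K=K(\eta)$. Define
\[
 f_j=\sum_{|\omega|\le K,\ \max\omega\le j}v_\omega,\qquad\hat b^j=\sum_{|\omega|\le K,\ \max\omega\le j}p_\omega,\qquad f=f_J.
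\]
Then $f_j$ depends only on $H_1,\dots,H_j$, and the increments of $\hat b^j$ lie between $(1-\eta)c^j$ and $c^j$. By \eqref{eq:words}, Cauchy--Schwarz on each interval $[w_i^{j-1},w_i^j]$, and \eqref{eq:ints},
\begin{equation}\label{eq:fHf}
\begin{aligned}
 \ip f{Hf}\approx2\sum_{j=1}^J\Bigl\|\frac{\hat b^j-\hat b^{j-1}}{g^j}\Bigr\|_1
 &\ge2(1-\eta)\sum_{i,j}\sqrt{c_i^j(w_i^j-w_i^{j-1})}\\
 &\ge2\sum_iu_i-C\eta\theta.
\end{aligned}
\end{equation}

\step{The change of measure}
Let $U=\{i:b_i\ge\eta\}$, so that $|U|\le\theta/\eta$, and let $S^U$ be the restriction of $S$ to $U\times U$. Then
\begin{equation}\label{eq:SU}
 \ip{\hat b^j}{S^U\hat b^j}=Q(j/J)+O(\eta\Theta\theta).
\end{equation}
Let $\xi$ be either of the vectors $\bar f_jf_j$ and $\bar f_jf$. The rows of $S$ are bounded by $\eps^2$, so \eqref{eq:words} shows that each coordinate of $S^U(\xi-\hat b^j)$ has $L^2$ norm $O(\eps^3\theta)=O(\eps)$. Gaussian hypercontractivity gives $\sum_i\|\xi_i\|_{L^2}=O(\theta)$. Using \eqref{eq:words} once more,
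\begin{equation}\label{eq:quartic}
 \ip\xi{S^U\xi}\approx\ip\xi{S^U\hat b^j}\approx\ip{\hat b^j}{S^U\hat b^j}.
\end{equation}

Define $\widetilde H_j=H_j+J^{-1}S^U\circ(f_{j-1}f_{j-1}^*)$, where $\circ$ is the entrywise product. This map is triangular, so $f_{j-1}$ is also a function of $\widetilde H_1,\dots,\widetilde H_{j-1}$. The law of $(\widetilde H_j)$ is therefore given by the tilt with $M_j=\frac\beta2\one_Uf_{j-1}f_{j-1}^*\one_U$. At the point $(\widetilde H_j)$,
\[
 \log\mathcal L=\sum_j\Tr M_jH_j+\frac\beta{4J}\sum_j\ip{\bar f_{j-1}f_{j-1}}{S^U(\bar f_{j-1}f_{j-1})}.
\]
The first sum is centered with variance $O(\eps^{-2})$. Since $Q$ is monotone, its Riemann sums have error at most $\Theta\theta/J$. By \eqref{eq:param}, \eqref{eq:Q}, \eqref{eq:SU} and \eqref{eq:quartic}, we have $\log\mathcal L\le t+C\eta\Theta^2\eps^{-2}$ with probability tending to one as $\eps\to0$.

The same estimates and \eqref{eq:fHf} show that, with probability tending to one, $|f|^2=\theta(1+O(\eta))$ and
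\begin{align*}
 \Bigl\langle f,\Bigl(a+\sum_j\widetilde H_j\Bigr)f\Bigr\rangle
 &\ge\ip ab+2\sum_iu_i+2\sum_i(\sinh u_i-u_i)-C\eta\Theta\theta\\
 &=\theta(\ell-C\eta\Theta).
\end{align*}
Since $|\ell|\le C$, the proposition follows from \eqref{eq:target} when $\eta$ is small enough.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

By homogeneity we may assume $\rho(t)=1$. Put $\eps_0=\sigma_*$ and
\[
 \eps_i^{-2}=\max\{\eps_0^{-2},\,t+\log i\}.
\]
Then $s_i\le\eps_i$ and $t\le\eps_0^{-2}$. Deleting the first $k-1$ rows in \eqref{eq:Lambdastar} and using \eqref{eq:CS} gives $|\Lambda^*(t)|\le2$. Corollary~\ref{cor:free}, with $A=0$ and $Z=I$, and concentration give $|q(t)|\le C$. So \eqref{eq:main} is trivial when $\eps_0$ is bounded below in terms of $\delta$. It remains to prove, for fixed $\delta\in(0,1/2)$ and all small $\eps_0$, that
\[
 |q(t)-\Lambda^*|\le C\delta,\qquad\text{where }\Lambda^*=\Lambda^*(t).
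\]
Then \eqref{eq:mean} follows from \eqref{eq:iso} and Lemma~\ref{lem:forms}. Below, $o(\cdot)$ refers to $\eps_0\to0$ and is uniform in $n,a,S,t$.

\subsection{The lower bound}

Let $k$ attain the maximum in \eqref{eq:Lambdastar}. Remove the first $\lfloor k/2\rfloor$ rows, and put
\[
 \eps=\eps_{\lfloor k/2\rfloor+1},\qquad s=\max\{t+\log k-\delta^2\eps^{-2},1\}\le2\eps^{-2}.
\]
Let $N=\lceil k\eps^2/(2C_\delta)\rceil$, with $C_\delta$ from Proposition~\ref{prop:plant}. Apply that proposition $N$ times with budget $s$, each time also removing the supports already used. Fewer than $k$ rows are missing at each application. Each submatrix therefore has $\Lambda_T(s)\ge\Lambda^*-2\delta$.

We obtain tilts $\mathcal L_1,\dots,\mathcal L_N$ with disjoint supports. With $s'=s+\delta^2\eps^{-2}/2$, let
\[
 \Sigma=\sum_{p=1}^N\mathcal L_p\one\{\log\mathcal L_p\le s',\ \lmax(X)\ge\Lambda^*-3\delta\}.
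\]
Then $\E\Sigma\ge N/2$, and \eqref{eq:orth} gives $\E\Sigma^2\le Ne^{s'}+N^2$. Hence
\[
 \Prob(\lmax(X)\ge\Lambda^*-3\delta)\ge\tfrac18\min\{1,Ne^{-s'}\}.
\]
If $s>1$, then $Ne^{-s'}\ge e^{-t}$ for small $\eps_0$. If $s=1$, then $t+\log k<\eps^{-2}$, which forces $\eps=\eps_0$. In both cases the probability exceeds $\exp(-t-\delta^2\eps_0^{-2})$. By \eqref{eq:iso}, $q(t)\ge\Lambda^*-5\delta$.

\subsection{The upper bound}

Call a pair $(i,j)$ \emph{heavy} if $S_{ij}\ge\delta^2\max\{\eps_i,\eps_j\}^2$, and \emph{light} otherwise. Split $S=S^h+S^l$ and $H=H^h+H^l$ accordingly. Let $E=\Lambda^*+6\delta$. Since $\Lambda^*\ge\Lambda(0)$, we may define $m=m(E)$ and
\[
 X'=a+S^lm+H^h.
\]
The light entries have been replaced by a deterministic potential. We write $\Lambda'$ for the variational problem of $X'$. Corollary~\ref{cor:free} and concentration give an absolute constant $C_2\ge1$ such that $\|H^h\|\le C_2$ with probability $1-o(e^{-t})$.

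\step{1. Comparing the variational problems}
For each $k$ choose $B_k$ with $|B_k|<k$ and $\Lambda_{[n]\setminus B_k}(t+\log k)\le\Lambda^*$. Put
\[
 B'_k=B_k\cup\{i:(S(m-m^{B_k}))_i>\delta\}.
\]
By Lemma~\ref{lem:dyson}(iii), $|B'_k|\le C\delta^{-3}|B_k|$. We claim that
\begin{equation}\label{eq:compare}
 \Lambda'_T(t+\log k)\le\Lambda^*+2\delta\qquad\text{if }T\cap B'_k=\emptyset.
\end{equation}
Given an admissible $y$ on $T$, extend it by $2$. By \eqref{eq:dual}, there is $g>0$ on $[n]\setminus B_k$, extended by zero, such that $a+y^2/(4g)+Sg\le\Lambda^*+\delta$ there. Lemma~\ref{lem:dyson}(i) gives $g\ge m^{B_k}$. So $S^lm\le S^lg+\delta$ on $T$, and $a+S^lm+y^2/(4g)+S^hg\le\Lambda^*+2\delta$ on $T$. This proves \eqref{eq:compare}. The case $k=1$ gives $\Lambda'(0)\le\Lambda^*+2\delta$.

\step{2. Separating the scales}
Give $i$ the level $p\ge0$ for which $\delta^{p+1}<\eps_i/\eps_0\le\delta^p$. Since $S_{ij}\le\min\{\eps_i,\eps_j\}^2$, the levels of a heavy pair differ by at most one. Let $P=\lceil2C_2/\delta\rceil$, and let $V_p$ be the set of indices with levels in $[p,p+P)$. Cut $X'$ at every $P$th level boundary and average over the $P$ offsets. By \eqref{eq:levels}, on the event $\|H^h\|\le C_2$,
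\begin{equation}\label{eq:windows}
 \lmax(X')\le\max_{p\ge0}\lmax(X'_{V_p})+\delta,
\end{equation}
where empty windows are omitted.

\step{3. The union bound in one window}
Fix $p$. Put $\eps=\delta^p\eps_0$, $M=\max\{\delta^{-2P},C_2\}$ and $n'=\max V_p$. On $V_p$ we have $s_i\le\eps$ and $t+\log n'\le M\eps^{-2}$. The heavy degrees are at most $M\delta^{-2}\eps^{-2}\le\eps^{-3}$. So Proposition~\ref{prop:local} applies to $X'_{V_p}$; let $T_i$ be its balls.

Let $k(i)$ be the largest $k\le n'$ with $T_i\cap B'_k=\emptyset$. If $k(i)\le k<n'$, then $T_i$ meets $B'_{k+1}$. Hence at most $k\exp(2\eps^{-7/4})$ indices have $k(i)\le k$, and this is also true for $k=n'$. It follows that
\[
 \sum_{i\in V_p}\frac1{k(i)}\le(1+\log n')\exp(2\eps^{-7/4}).
\]
By \eqref{eq:compare} and Proposition~\ref{prop:small},
\[
 \Prob\bigl(\lmax(X'_{T_i})>\Lambda^*+3\delta\bigr)\le\frac{e^{-t}}{k(i)}\exp(-\delta^2\eps^{-2}/20).
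\]
Sum over $i$, add the exceptional probability of Proposition~\ref{prop:local}, and sum over $p$. With \eqref{eq:windows} this gives
\begin{equation}\label{eq:heavy}
 \Prob(\lmax(X')>E-\delta)=o(e^{-t}).
\end{equation}

\step{4. Restoring the light entries}
Let $F(x)=1/\max\{E-x,\delta\}$ and $G=F(X')$. By Lemma~\ref{lem:wick}, each moment of the expected spectral measure of $X'$ at $e_i$ differs by $o(1)$ from that of the measure $\mu'_i$ in Lemma~\ref{lem:dyson}(ii). The measures $\mu_i'$ have uniformly bounded supports, contained in $(-\infty,E-\delta]$. The method of moments therefore gives, uniformly in $i$,
\[
 \E g_i=\int\frac{\dd\mu'_i(x)}{E-x}+o(1)\le m_i+o(1).
\]
The inequality holds by Lemma~\ref{lem:dyson}(i), because $m$ also solves the Dyson equation of $X'$.

The map $A\mapsto F(A)$ is $\delta^{-2}$-Lipschitz in the Hilbert--Schmidt norm, and $\|S^le_i\|_2\le\eps_i$. So $(S^lg)_i$ is a $C\delta^{-2}\eps_i\eps_0$-Lipschitz function of standard Gaussians. Hence $S^lg\le S^lm+\delta$ outside an event of probability
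\[
 \sum_i\exp\bigl(-\delta^6\eps_0^{-2}(t+\log i)/C\bigr)=o(e^{-t}).
\]

Next let $\tilde s_1\ge\tilde s_2\ge\cdots$ be the numbers $s_i$ computed for $S^l$, in decreasing order. Then $\tilde s_1\le\delta\eps_0$. A light pair $i\le j$ with $S_{ij}\ge s^2$ has $1+\log i\le\delta^2/s^2$, and each row has at most $s^{-2}$ entries of this size. Taking $s=\tilde s_k>0$ gives $k\le e^{\delta^2/s^2-1}(1+s^{-2})$. Therefore $\tilde s_k^2(1+\log k)\le2\delta^2$ for small $\eps_0$.

Condition on a value of $H^h$ for which $\lmax(X')\le E-\delta$ and $S^lg\le S^lm+\delta$. Apply Corollary~\ref{cor:free} to $H^l$, with $A=a+H^h$ and $Z=E-S^lm$. Since $(Z-A)^{-1}=G$, we get $\E[\lmax(X)\mid H^h]\le E+C\delta$. As $\tilde s_1\sqrt t\le\delta$, concentration and \eqref{eq:heavy} give
\[
 \Prob(\lmax(X)>\Lambda^*+C\delta)\le e^{-2t}+o(e^{-t})\le e^{-t}.
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

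\subsection{The corollaries}

Corollary~\ref{cor:LD} was derived in Section~\ref{sec:main}.

\begin{proof}[Proof of Corollary~\ref{cor:norm}]
Symmetry and concentration give $\E\|H\|=\E\lmax(H)+O(\sigma_*)$, and $\rho(1)\le C\E\|H\|$ by \eqref{eq:LvHY}. The first claim follows from \eqref{eq:mean}.

In the transitive case $\sigma_*\le\rho(1)/\sqrt{\log n}$, and clearly $\Lambda^*(0)\le\Lambda(\log n)$. Fix $\eta\in(0,1/2)$, let $k=\lceil\eta n\rceil$, and let $(r,y)$ be optimal for $\Lambda(\log k)$. If $|B|<k$, some translate of $r$ has mass at most $\eta$ on $B$. By \eqref{eq:CS}, deleting this mass and renormalizing loses at most $C\sqrt\eta\rho(1)$. Hence
\[
 \Lambda^*(0)\ge\Lambda(\log n)-2\sigma_*\sqrt{\log(1/\eta)}-C\sqrt\eta\rho(1).
\]
Let $n\to\infty$ and then $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Rounding the $a_i$ to a grid of mesh $\delta$ changes $\lmax(X)$ by at most $\delta$. It also changes $\Lambda_\mu$ by at most $\delta$. For one inequality, average $f$ and $y^2$ over cells; for the other, take $\mathrm d\nu/\mathrm d\mu$, $f$ and $y$ constant on cells. So we may assume that $\mu$ has finite support. In the variables $(\nu,\nu f,\nu y^2)$ the problem is concave, so $\Lambda_\mu$ is continuous on $(0,\infty)$.

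There are polynomially many empirical laws $\nu$, each of probability $\exp(-n\KL(\nu|\mu)+O(\log n))$. By Remark~\ref{rem:average} and Corollary~\ref{cor:LD}, the conditional quantile $q(n\tau')$ equals, up to $o(1)$, the supremum in $\Lambda_\mu$ with $\nu$ frozen and constraint $\int I(y)\dd\nu\le\tau'$. This holds uniformly in $\nu$ and in $\tau'$ in compact subsets of $(0,\infty)$.

For the upper bound, discard the laws with $\KL(\nu|\mu)>\tau+\eta$, and use $\tau'=\tau+2\eta-\KL(\nu|\mu)$ for the others. The upper limit of the quantile is then at most $\Lambda_\mu(\tau+2\eta)$. For the lower bound, take a triple $(\nu,f,y)$ admissible at level $\tau-2\eta$. Approximate $\nu$ by empirical laws with the same support, and use $\tau'=\tau-\eta-\KL(\nu|\mu)$. The lower limit is then at least $\Lambda_\mu(\tau-2\eta)$. Let $\eta\downarrow0$.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

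To first order, the rate function $I$ governs the upper tail for every variance profile. Values of $y_i$ close to $2$ on many rows describe a collective deviation, with the exponent $3/2$ of the Tracy--Widom tail. Large values on a few rows describe large entries, with a quadratic cost. The geometry enters only through $\sqrt{r_i(Sr)_i}$ and through the number of places where a deviation can occur.

Three questions remain open. First, our dependence of $C_\delta$ on $\delta$ is poor, so the theorem does not reach polynomially small deviations. Second, we assume that the deformation is diagonal. Proposition~\ref{prop:max} allows any self-adjoint deformation, but the construction of Section~\ref{sec:plant} does not. Third, the entries are Gaussian. At critical sparsity the answer for other entries should depend on their law.

\appendix
\section{Proof of Lemma~\ref{lem:wick}}\label{app:wick}

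Normalize $|v|=1$ and $\|D_l\|=1$, and expand $\E\ip v{Mv}$ by Wick's formula. A pairing, together with a choice of one of the covariance terms for each pair, identifies some of the $p+1$ summation indices. This produces a connected multigraph with one edge, of weight at most $S_{ij}$, for each pair. The graph is a tree exactly when the pairing is noncrossing and every pair is traversed in opposite directions. These terms add up to $\ip v{\mathcal N(M)v}$.

For any other graph, bound the two endpoint factors by $|v_iv_{i'}|\le(|v_i|^2+|v_{i'}|^2)/2$. Choose a spanning tree, and bound each remaining edge by $\eps^2$; there is at least one such edge. Summing from the leaves toward the weighted endpoint, with $\sigma\le1$, bounds the term by $\eps^2$. This proves the first estimate.

In particular, $\E|M'v|^2\le C_p$ for every initial or final segment $M'$ of $M$ and for its adjoint. Gaussian hypercontractivity, applied to each coordinate, gives $\E|M'v|^4\le C_p$. The derivative of $\ip v{Mv}$ with respect to $H_j$ is a sum of at most $p$ maps $A\mapsto\ip{M'v}{AM''v}$ built from such segments. For deterministic vectors, $\E|\ip x{H_jx'}|^2\le2\eps^2|x|^2|x'|^2$. The Gaussian Poincar\'e inequality now gives $\Var\ip v{Mv}\le C_p\eps^2$.\qed

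\end{document}
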